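# Lattices in simple Lie groups of rank at least three are flexibly stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every lattice in a connected simple Lie group of real rank at least three is flexibly stable in permutations. We also determine exactly which of these lattices are flexibly Hilbert–Schmidt stable. They include $\mathrm{SL}_n(\mathbb Z)$ for $n\ge4$ and $\mathrm{Sp}_{2g}(\mathbb Z)$ for $g\ge3$. As a consequence, Deligne's central extension of $\mathrm{Sp}_{2g}(\mathbb Z)$, $g\geq 3$, is neither hyperlinear nor sofic.

## 1. Introduction

Given dimensions $d=d_n$, put $\|x\|=(\operatorname{Tr}(x^*x)/d)^{1/2}$. Matrices of different sizes are compared by padding with zeros. An *asymptotic representation* of a group $\Gamma$ is a sequence of maps $\varphi_n:\Gamma\to U(d_n)$ such that
$$\|\varphi_n(\gamma\gamma')-\varphi_n(\gamma)\varphi_n(\gamma')\|\to0\qquad(\gamma,\gamma'\in\Gamma).$$
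The group is *flexibly HS-stable* if for every such sequence there are homomorphisms $\pi_n:\Gamma\to U(d_n')$ with $d_n'/d_n\to1$ and $\|\varphi_n(\gamma)-\pi_n(\gamma)\|\to0$ for all $\gamma$. It is *flexibly P-stable* if the same holds with permutation matrices in place of unitaries. On permutation matrices, the squared distance is twice the normalized Hamming distance.

### Previous results

Becker and Lubotzky [BL] showed that an infinite residually finite Kazhdan group is never stable if one requires $d_n'=d_n$. They introduced the flexible notions and raised the question whether groups such as $\mathrm{SL}_n(\mathbb Z)$ satisfy them.

Bowen and Burton [BB] showed that flexible P-stability of $\mathrm{PSL}_n(\mathbb Z)$, $n\ge5$, would give a nonsofic group. Dogon [Do] showed that flexible HS-stability of $\mathrm{Sp}_{2g}(\mathbb Z)$ would give a nonhyperlinear central extension. The unconditional stability theorems for higher rank lattices concern other notions, such as the unnormalized Frobenius norm [DGLT, BLSW], or errors that are uniformly small on the whole group [BC]. To my knowledge, no infinite residually finite Kazhdan group was known to be flexibly stable in either sense above.

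Nonsofic groups [OAI], nonhyperlinear groups [Th, ALT] and hyperlinear nonsofic groups [BJ] were constructed in 2026. These constructions left the classical candidate, Deligne's group, undecided. Its soficity is listed as open in [FGS], and its hyperlinearity in [CF].

### New results

**Theorem A.** *Let $G$ be a connected Lie group whose Lie algebra is simple of real rank at least $3$. Let $\Gamma<G$ be a lattice, and let $\widetilde\Gamma$ be its preimage in the universal cover of $G$.*

1. *$\Gamma$ is flexibly P-stable.*
2. *$\widetilde\Gamma$ is flexibly HS-stable.*
3. *$\Gamma$ is flexibly HS-stable if and only if $\pi_1(G)$ has finite image in the profinite completion of $\widetilde\Gamma$.*

Let $D_g$ be the preimage of $\mathrm{Sp}_{2g}(\mathbb Z)$ in the universal cover of $\mathrm{Sp}_{2g}(\mathbb R)$. It is a central extension by $\mathbb Z$. Deligne [De] proved that, for $g\ge2$, every finite index subgroup of $D_g$ contains $2\mathbb Z$.

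**Corollary B.** *The groups $\mathrm{SL}_n(\mathbb Z)$ and $\mathrm{PSL}_n(\mathbb Z)$ for $n\ge4$, and $\mathrm{Sp}_{2g}(\mathbb Z)$ for $g\ge3$, are flexibly P-stable and flexibly HS-stable.*

**Corollary C.** *For $g\ge3$ and $k\ge3$, the groups $D_g$ and $D_g/k\mathbb Z$ are not hyperlinear, and hence not sofic.*

Thus a central extension of a residually finite group by $\mathbb Z/3$ need not be hyperlinear. This answers the question on finite central extensions discussed in [CF]. Our proof does not cover rank two, and in particular does not cover $\mathrm{SL}_3(\mathbb Z)$.

### Method

A loose motivation is an idea of Frączyk and Lowe [FL]. They turn a minimal submanifold of low codimension into a vector in $L^2(\Gamma\backslash G)$. Geometry forces this vector to stay correlated with its distant translates. Decay of matrix coefficients then forces its constant part to be large.

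An almost action of $\Gamma$ can be viewed as a cover of the locally symmetric space with little branching, which is again a phenomenon of low codimension. We work in $L^2(G/\Gamma;M_d)$, where $G$ acts only approximately. Commutation with a subgroup is the source of persistent correlation. An asymptotic Howe–Moore theorem (§3) supplies the decay.

In §4 we use this to make one diagonal element act exactly and weakly mixingly. In §5 we spread exactness along the Dynkin diagram.

We also use the repair of almost automorphisms due to Kun and Thom [KT], and the principle of Alekseev and Thom [AT] that an ergodic centralizer forces exact relations. The only recent result used without proof is the theorem of [ALT] stated in §6.

## 2. Set-up

**Limits.** Fix a nonprincipal ultrafilter $\omega$. Limits in $n$ are taken along $\omega$, assertions are made for $\omega$-almost all $n$, and the index $n$ is usually omitted. It suffices to prove stability in this form. Indeed, our groups are finitely generated, and a counterexample has a subsequence that stays away from all representations on a generating set.

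An asymptotic statement proved for all sequences holds uniformly over any family that satisfies its hypotheses uniformly: choose a nearly worst member for each $n$. We use this repeatedly.

Call an asymptotic representation $\varphi$ *irreducible* if every operator-norm bounded sequence of matrices that asymptotically commutes with each $\varphi(\gamma)$ is asymptotically scalar. Sections 2–5 prove the following.

**Theorem 2.1.** *Let $G,\Gamma$ be as in Theorem A, with $G$ simply connected. Every irreducible asymptotic representation $\varphi$ of $\Gamma$ is asymptotic to a sequence of representations of dimension $d+o(d)$.*

We keep these hypotheses until §6, and we assume $\varphi(1)=1$.

### Lie theory

Let $A=\exp\mathfrak a$, where $\mathfrak a$ is a maximal split abelian subalgebra. Let $\Phi$ be the set of indivisible restricted roots and $\Delta$ a set of simple roots. Put $U_\alpha=\exp(\mathfrak g_\alpha+\mathfrak g_{2\alpha})$. For $J\subset\Delta$ put
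$$G_J=\langle U_{\pm\alpha}:\alpha\in J\rangle,\qquad A_J=\exp\bigcap_{\alpha\in J}\ker\alpha,\qquad L_J=G_JA_J .$$
These are closed connected subgroups. The group $G_J$ is perfect, $A_J$ centralizes $G_J$, and $A\subset L_J$. If $J$ is connected in the Dynkin diagram, then $G_J$ has a simple Lie algebra of real rank $|J|$.

In particular, for an edge $e=\{\alpha,\beta\}$ the group $G_e$ has property (T), as do $G$ and $\Gamma$. This holds even when the centre is infinite [BHV, §3.5]. Since the rank is at least three, $A_e\ne1$.

The diagram is a tree whose edges are single, except for at most one double edge. Call a vertex *good* if it lies on a single edge. A vertex lying on two edges is good, so every edge contains a good vertex.

We use one consequence of Baire's theorem.

**(B)** If a locally compact group is generated by an increasing union of symmetric compact sets $C_k\ni1$, then every compact subset lies in some $C_k^k$.

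### Induction to $G$

Let $Z=G/\Gamma$ with its invariant probability measure. Every element of $A\setminus\{1\}$ acts ergodically on $Z$, by Mautner's lemma.

An *element of degree $g\in G$ and size $k$* is a measurable function $x:Z\to M_k(\mathbb C)$, labelled by $g$. If $y$ has degree $h$, define $xy$ and $x^*$, of degrees $gh$ and $g^{-1}$, by
$$(xy)(z)=x(hz)y(z),\qquad x^*(z)=x(g^{-1}z)^* .$$
Bounded elements act on $L^2(Z;\mathbb C^k)$ by $(x\xi)(gz)=x(z)\xi(z)$. Put
$$\|x\|^2=\frac1d\int_Z\operatorname{Tr}x(z)^*x(z)\,dz .$$
Then $\|x^*\|=\|x\|$ and $\|yxy'\|\le\|y\|_\infty\|x\|\|y'\|_\infty$. A *scalar* is a constant multiple of the identity, of degree $1$. A sequence is *bounded* if it is bounded in $\|\cdot\|_\infty$.

For elements of equal degree, write
$$x\approx y\ \text{ if }\ \|x-y\|\to0,\qquad x\sim y\ \text{ if }\ \min_{|\lambda|=1}\|x-\lambda y\|\to0 .$$
Degrees may depend on $n$. All sizes will be $d+o(d)$. Cutting or padding between such sizes changes a bounded sequence by $o(1)$, so it does not affect these relations.

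Choose a Borel section $s:Z\to G$, and let $c(g,z)=s(gz)^{-1}gs(z)\in\Gamma$. Define a unitary of degree $g$ by
$$u_g(z)=\varphi(c(g,z)),\qquad\text{and put}\quad \operatorname{Ad}_gx=u_gxu_g^* .$$
These have two basic properties:
$$u_gu_h\approx u_{gh}\quad\text{uniformly for $g,h$ in compact sets;}\tag{1}$$
$$\text{for fixed $n$ and $x$ of degree $1$,}\quad\|\operatorname{Ad}_gx-x\|\to0\ \text{ as }g\to1.\tag{2}$$

For (1), take $K\subset Z$ of measure close to one with $s(K)$ relatively compact. When $z,hz,ghz\in K$, the cocycle values involved lie in a fixed finite set. For (2), continuity of translation in $L^1(G)$ gives $c(g,\cdot)\to1$ in measure, and translation is continuous in $L^2(Z)$.

Let $H\le G$ be closed. A bounded sequence $x$ whose degrees centralize $H$ is *$H$-central* if $\operatorname{Ad}_hx\approx x$ uniformly on compact subsets of $H$. By (1) and (B), it suffices to check this on finitely many closed subgroups generating $H$.

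**Lemma 2.2.** *Let $\pi:\Gamma\to U(k)$ be a sequence of maps with $\pi(1)=1$, and let $B:Z\to M_k$ be a bounded sequence. Suppose that*
$$\int_Z\|B(gz)-\varphi(c(g,z))B(z)\pi(c(g,z))^*\|^2dz\to0$$
*uniformly on compact sets of $g$. Then $B\approx B_0$ for a constant $B_0=B(z_0)$, and $\varphi(\gamma)B_0\pi(\gamma)^*\approx B_0$ for every $\gamma$.*

*Proof.* Fix $\gamma$, and take $K$ as above. For $z,z'\in K$, the element $g=s(z')\gamma s(z)^{-1}$ lies in a fixed compact set. It satisfies $gz=z'$ and $c(g,z)=\gamma$. For fixed $z$, the map $z'\mapsto g$ is injective and measure preserving, since $G$ is unimodular. Integrating over $g$ and letting $K$ exhaust $Z$ gives
$$\iint\|B(z')-\varphi(\gamma)B(z)\pi(\gamma)^*\|^2\,dz\,dz'\to0 .$$
The case $\gamma=1$ provides $z_0$, and the general case gives the second claim. ∎

Taking $\pi=\varphi$ and using irreducibility, we see that *every $G$-central sequence of degree $1$ is asymptotically scalar*.

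## 3. An asymptotic Howe–Moore theorem

**Proposition 3.1.** *If $\beta$ is good, every $G_\beta$-central sequence of degree $1$ is asymptotically scalar.*

The ordinary Howe–Moore theorem does not apply, because the ultraproduct representation of $G$ is discontinuous. We rule out rapid oscillation with a defect measure, in the sense of Tartar and Gérard [Gé].

**Lemma 3.2.** *Let a group $H$ act linearly on $V=\mathbb R^k$ with determinant one. Suppose it preserves no probability measure on the sphere $\Sigma$ of rays in $V^*$. Let $F_n:V\to\mathcal K_n$ be uniformly bounded measurable maps into separable Hilbert spaces.*

*Suppose that for each affine map $b\in V\rtimes H$ there are unitaries $R_{b,n}$ of $\mathcal K_n$ with $F_n\circ b-R_{b,n}F_n\to0$ uniformly on compact sets. Then, for every real $f\in C_c^\infty(V)$,*
$$\lim_{r\to0}\lim_n\sup_{|w|\le r}\|(fF_n)(\cdot+w)-fF_n\|_{L^2}=0 .$$

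*Proof.* Take the weak limit of the measures $\|\widehat{fF_n}(\eta)\|^2d\eta$ on the radial compactification $V^*\cup\Sigma$. Let $\nu_f$ be its restriction to $\Sigma$. By Plancherel's theorem it suffices to show that $\nu_f=0$.

The hypothesis gives $\nu_{f\circ h}=(h^{T})_*\nu_f$ for $h\in H$. We show that $\nu_f$ depends only on $\int f^2$. It is then $H$-invariant, and hence zero.

Fix $p\in C^\infty(\Sigma)$, and a smooth function $\chi$ that vanishes near $0$ and equals $1$ outside the unit ball. Let $P_R$ be the Fourier multiplier with symbol $p(\eta/|\eta|)\chi(\eta/R)$. This symbol has Lipschitz constant $O(1/R)$. Therefore
$$\|[P_R,f]\|_{L^2\to L^2}\le \frac CR\int|\eta|\,|\hat f(\eta)|\,d\eta .\tag{3}$$
Choose a real $f_0\in C_c^\infty(V)$ equal to $1$ on the support of $f$. Using ultralimits, define
$$\Lambda(f)=\lim_{R\to\infty}\lim_n\langle P_R(fF_n),f_0F_n\rangle .$$
By (3), this is independent of $f_0$, and $\Lambda(f^2)=\int p\,d\nu_f$.

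The functional $\Lambda$ is linear, and it is bounded by a multiple of $\|f\|_\infty$ on functions supported in a fixed compact set. The hypothesis on translations makes it translation invariant. So $\Lambda$ is a multiple of Lebesgue measure, which proves the claim. ∎

**Lemma 3.3.** *Let $\mathfrak n=V\oplus\mathfrak n'$ be a subalgebra, where $V$ and $\mathfrak n'$ are $G_J$-invariant sums of root spaces, with all roots positive or all negative. Assume that $[\mathfrak n,\mathfrak n]\subset\mathfrak n'$ and that no root occurring in $V$ is orthogonal to all of $J$.*

*If $x$ has degree $1$ and is both $G_J$-central and $\exp\mathfrak n'$-central, then it is $\exp\mathfrak n$-central.*

*Proof.* Put $F(v)=\operatorname{Ad}_{\exp v}x$ for $v\in V$. Uniformly on compact sets,
$$F(v+w)\approx\operatorname{Ad}_{\exp w}F(v),\qquad F(hv)\approx\operatorname{Ad}_hF(v)\quad(h\in G_J).\tag{4}$$

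By Poincaré recurrence, a probability measure on $\Sigma$ invariant under a unipotent one-parameter group is supported on rays of fixed vectors. The group $G_J$ is generated by such one-parameter groups and fixes no nonzero vector in $V^*$. So Lemma 3.2 applies.

By (4), $\|F(v+w)-F(v)\|=\|F(w)-x\|+o(1)$ uniformly on compact sets. We conclude that
$$\lim_{r\to0}\lim_n\sup_{|w|\le r}\|F(w)-x\|=0 .$$

For each $r>0$, any bounded subset of a root space in $V$ is moved into $\{|w|\le r\}$ by some $h\in A\cap G_J$. Also $\|F(hw)-x\|=\|F(w)-x\|+o(1)$, by (4) and $G_J$-centrality. Hence $F(w)\approx x$ uniformly on bounded subsets of each of these root spaces. Their exponentials, together with $\exp\mathfrak n'$, generate $\exp\mathfrak n$. Now apply (B). ∎

*Proof of Proposition 3.1.* We spread centrality of $x$ through the diagram by two moves.

(i) Suppose $x$ is $G_\beta$-central and $\{\beta,\mu\}$ is a single edge. Apply Lemma 3.3 with $J=\{\beta\}$, $V=\mathfrak g_\mu\oplus\mathfrak g_{\beta+\mu}$ and $\mathfrak n'=0$. Do the same for the opposite roots. This shows that $x$ is $G_\mu$-central.

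(ii) Suppose $x$ is $G_e$-central for a single edge $e=\{\alpha,\beta\}$, and $\{\beta,\mu\}$ is a double edge. These three roots span a system of type $B_3$, $C_3$ or $BC_3$, with $\alpha=\varepsilon_1-\varepsilon_2$ and $\beta=\varepsilon_2-\varepsilon_3$. Put
$$\mathfrak n_1=\bigoplus_i\mathfrak g_{\varepsilon_i},\qquad\mathfrak n_2=\bigoplus_{i\le j}\mathfrak g_{\varepsilon_i+\varepsilon_j},$$
where some summands may be zero. None of these roots is orthogonal to both $\alpha$ and $\beta$. Apply Lemma 3.3 with $J=e$, first to $(V,\mathfrak n')=(\mathfrak n_2,0)$ and then to $(\mathfrak n_1,\mathfrak n_2)$. Do the same for the opposite roots. Again $x$ is $G_\mu$-central.

Starting from a good vertex, these moves reach every vertex. So $x$ is $G$-central, and hence asymptotically scalar. ∎

Applying the proposition to $x^*y$ gives a uniqueness principle.

**Corollary 3.4.** *Let $\beta$ be good. If $x$ and $y$ have the same degree, are $G_\beta$-central, and satisfy $x^*x\approx y^*y\approx1$, then $x\sim y$.*

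## 4. One exact, weakly mixing element

First we approximate all powers of a diagonal element without accumulating errors. The repair step is a version of the argument of [KT].

**Lemma 4.1.** *Let $e$ be an edge and $a\in A_e$. There are unitaries $\psi(m)$ of degree $a^m$ and size $d$ that are $G_e$-central uniformly in $m\in\mathbb Z$.*

*Proof.* Put $H=G_e$. By property (T), there are a compact generating neighbourhood $Q$ of $1$ in $H$ and a constant $\kappa$ such that
$$\operatorname{dist}(\xi,\mathcal H^H)\le\kappa\sup_{h\in Q}\|h\xi-\xi\|$$
in every continuous unitary representation $\mathcal H$. Put $D(x)=\sup_{h\in Q}\|\operatorname{Ad}_hx-x\|$. Fix $\delta_0>0$ with $(1+3\kappa)\delta_0<1/2$.

*Claim. If $x$ is a sequence of unitaries with degrees in $A_e$ and $D(x)\le\delta_0$, then there are unitaries $x'$ of the same degrees with $D(x')\to0$.*

For a probability density $f\in C_c(H)$, put $x_f=\int f(h)\operatorname{Ad}_hx\,dh$. This is a contraction, and $\|x_f-x_{f'}\|\le\|f-f'\|_1$. By (1), $\operatorname{Ad}_hx_f\approx x_{hf}$ uniformly on compact sets of $h$, where $hf$ is the left translate.

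Hence the classes $[x_f]$ in the Hilbert space ultraproduct span a *continuous* unitary representation of $H$. By compactness of $Q$, the same estimates give
$$\lim_nD(x_f)=\sup_{h\in Q}\|h[x_f]-[x_f]\| .$$

Take $f$ supported in $Q$. Then $\|x_f-x\|\le\delta_0$ and $D(x_f)\le3\delta_0$. So the projection of $[x_f]$ onto the invariant vectors has norm greater than $1/2$. This projection lies in the closed convex hull of the orbit, and is therefore a limit of vectors $[x_{f'}]$. A diagonal choice gives contractions $y$, of the same degrees as $x$, with $\|y\|\ge1/2$ and $D(y)\to0$.

By Proposition 3.1, $y^*y\approx\lambda$ for a scalar $\lambda\ge1/4$. A unitary polar factor $x'$ of $y$ then satisfies $x'\approx\lambda^{-1/2}y$. This proves the claim.

Let $D_n(m)$ be the infimum of $D$ over unitaries of degree $a^m$. The claim says that
$$\delta_n:=\sup\{D_n(m):D_n(m)<\delta_0\}\to0 .$$
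We have $D_n(0)=0$ and $D_n(m\pm1)\le D_n(m)+D(u_{a^{\pm1}})$. Also $D(u_{a^{\pm1}})\to0$ by (1). Once $\delta_n+D(u_{a^{\pm1}})<\delta_0$, induction on $|m|$ gives $D_n(m)\le\delta_n$ for all $m$. ∎

Choose a path $\alpha_1,\alpha_2,\alpha_3$ in the diagram such that $e_0=\{\alpha_2,\alpha_3\}$ is a single edge. Then $\alpha_3$ is good, and $G_{\alpha_1}$ commutes with $G_{\alpha_3}$. Fix $a\in A_{e_0}$ with $\alpha_1(\log a)\ne0$, and take $\psi(m)$ from Lemma 4.1.

**Lemma 4.2.** *Let $x$ be a bounded sequence of degree $1$ with $\psi(m)x\psi(m)^*\sim x$ uniformly in $m$. Then $x$ is asymptotically scalar.*

*Proof.* Let $g$ range over a compact subset of $U_{\alpha_1}$, or of $U_{-\alpha_1}$. Restrict $m$ to the half-line along which $g_m=a^mga^{-m}$ tends to $1$. All the $g_m$ lie in one compact set.

The unitaries $\psi(m)u_g\psi(m)^*$ and $u_{g_m}$ have the same degree, and both are $G_{\alpha_3}$-central uniformly in $g$ and $m$. Corollary 3.4 gives $\psi(m)u_g\psi(m)^*\sim u_{g_m}$ uniformly. Conjugating by $\psi(m)$, we obtain
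$$\|\operatorname{Ad}_gx-x\|\le\|\operatorname{Ad}_{g_m}x-x\|+o(1),$$
where $o(1)$ does not depend on $g$ or $m$. Let $|m|\to\infty$ *with $n$ fixed*. By (2), the first term on the right tends to zero. Hence $x$ is $G_{\alpha_1}$-central.

For any sequence $h=h_n$ in a compact subset of $G_{e_0}$, the sequence $u_h^*xu_h$ also satisfies the hypothesis. Therefore $\operatorname{Ad}_{hgh^{-1}}x\approx x$ uniformly on compact sets of $(h,g)\in G_{e_0}\times G_{\alpha_1}$.

The elements $hgh^{-1}$ generate a nontrivial connected normal subgroup of $G_{\{\alpha_1,\alpha_2,\alpha_3\}}$, so they generate that whole group. By (B), $x$ is $G_{\alpha_3}$-central. Proposition 3.1 finishes the proof. ∎

We need an elementary fact about eigenvectors. Let $t$ be a unitary of size $k$ with degree in $A\setminus\{1\}$. Then $\operatorname{Ad}t:x\mapsto txt^*$ acts unitarily on the square-integrable elements of size $k$ and of any fixed degree commuting with $\deg t$.

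**(E)** The eigenvectors of $\operatorname{Ad}t$ are bounded functions, and its eigenspaces have dimension at most $k^2$.

Indeed, for $x,y$ in one eigenspace, the function $z\mapsto\operatorname{Tr}y(z)^*x(z)$ is invariant under $\deg t$, and so is constant by ergodicity. Thus an orthonormal family in the eigenspace is orthonormal almost everywhere.

Call $t$ *weakly mixing* if the only eigenvectors of $\operatorname{Ad}t$ in degree $1$ are scalars.

**Proposition 4.3.** *There is a weakly mixing unitary $T$, of degree $a$ and size $d'=d+o(d)$, with $T^m\sim\psi(m)$ uniformly in $m$.*

*Proof.* **Step 1: phases.** By Corollary 3.4, $\psi(m)\psi(k)\approx b(m,k)\psi(m+k)$ uniformly, for some $b(m,k)$ in the unit circle $\mathbb T$. Associativity gives $\partial b=e^{i\theta}$ for a real $3$-cochain $\theta$ on $\mathbb Z$ with $\|\theta\|_\infty\to0$.

The cochain $\partial\theta$ is small and takes values in $2\pi\mathbb Z$, so it vanishes. Averaging with an invariant mean gives $\theta=\partial\tau$ with $\|\tau\|_\infty\le\|\theta\|_\infty$. The cocycle $be^{-i\tau}$ is a coboundary, because $H^2(\mathbb Z;\mathbb T)=0$. After changing phases, we may therefore assume that
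$$\psi(m)\psi(k)\approx\psi(m+k)\quad\text{uniformly in }m,k .$$

**Step 2: dilation.** We adapt the argument of [DOT]. On finitely supported families $(\xi_m)_{m\in\mathbb Z}$ in $L^2(Z;\mathbb C^d)$, use an invariant mean to define the squared seminorm
$$\operatorname*{mean}_k\Big\|\sum_m\psi(k+m)\xi_m\Big\|^2 .$$
Let $\mathcal L$ be the resulting separable Hilbert space. Moving each entry from position $m$ to position $m+1$ defines a unitary $\mathbf T$ of $\mathcal L$.

The formula $f\cdot(\xi_m)=((f\circ a^m)\xi_m)$ defines a normal representation of $L^\infty(Z)$, and $\mathbf Tf\mathbf T^{-1}=f\circ a^{-1}$. Hence $\mathcal L=\int^\oplus\mathcal L_z\,dz$, and $\mathbf T$ maps $\mathcal L_z$ unitarily onto $\mathcal L_{az}$.

Inclusion at position $0$ is a field of isometries $V:\mathbb C^d\to\mathcal L_z$. It satisfies
$$V^*\mathbf T^mV=\operatorname*{mean}_k\psi(k)^*\psi(k+m)\approx\psi(m)\quad\text{uniformly in }m .$$
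We use the same formula for $\|\cdot\|$ on fields of operators. Expanding the square gives $\mathbf T^mV\approx V\psi(m)$. So $P=VV^*$ satisfies $\mathbf T^mP\mathbf T^{-m}\approx P$ uniformly.

Let $y$ be the element of least norm in the closed convex hull of the $\mathbf T^mP\mathbf T^{-m}$. It is invariant, $0\le y\le1$, and $y\approx P$. The projection $P'=1_{[1/2,1]}(y)$ is invariant and is a nearest projection to $y$. Hence $P'\approx P$.

**Step 3: a frame.** Let $P'\approx P$ be any invariant field of projections. By ergodicity it has constant rank $d'$, and $|d'-d|\le d\|P-P'\|^2=o(d)$.

Let $V_0$ be the restriction of $V$ to the first $\min(d,d')$ coordinates. Write $P'V_0=W|P'V_0|$, where $W$ is a field of isometries into $P'\mathcal L_z$. Then $\|W-P'V_0\|\le\|(1-P')V_0\|\to0$.

Complete $W$ to a measurable orthonormal frame $V':\mathbb C^{d'}\to P'\mathcal L_z$. Then $V'\approx V$. So $T=V'^*\mathbf TV'$ is a unitary of degree $a$ with $T^m\approx\psi(m)$ uniformly.

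**Step 4: weak mixing.** By (E), the fixed algebra $\mathcal C$ of $\operatorname{Ad}T$ in degree $1$ is finite-dimensional. By Lemma 4.2, every sequence of projections in $\mathcal C$ is asymptotic to $0$ or to $1$. Write $1$ as a sum of minimal projections of $\mathcal C$. Looking at the partial sums, we see that one summand $p$ satisfies $p\approx1$.

Replace $P'$ by $V'pV'^*$ and repeat Step 3. Now $\mathcal C=\mathbb C$.

If $x$ is an eigenvector of $\operatorname{Ad}T$ in degree $1$, then $x^*x\in\mathcal C$, so we may take $x$ unitary. By Lemma 4.2 it is asymptotically scalar, and therefore $\int\operatorname{Tr}x\ne0$. Since $\operatorname{Ad}T$ preserves this integral, the eigenvalue is $1$. Hence $x$ is scalar. ∎

## 5. From one element to the whole group

Fix $d'$ and $T$ from Proposition 4.3. Let $\mathcal U=L^0(Z;U(d'))\rtimes G$ be the Polish group of unitaries of size $d'$ and arbitrary degree. Put $\mathcal P=\mathcal U/\mathbb T$. The degree is a continuous homomorphism $\mathcal P\to G$.

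Conjugation, weak mixing, centrality and the relation $\sim$ all make sense for elements of $\mathcal P$. Write $C(t)$ for the centralizer of $t$ in $\mathcal P$.

**Lemma 5.1.** *Let $t\in\mathcal P$ be weakly mixing. Then the degree map is injective on $C(t)$. Every $t'\in C(t)$ with degree in $A\setminus\{1\}$ is weakly mixing.*

*Proof.* An element of $C(t)$ of degree $1$ is represented by an eigenvector of $\operatorname{Ad}t$, hence by a scalar.

By (E), each eigenspace of $\operatorname{Ad}t'$ in degree $1$ is finite-dimensional. It is invariant under $\operatorname{Ad}t$, so it is spanned by eigenvectors of $\operatorname{Ad}t$. These are scalars. ∎

An *exact lift* of a closed subgroup $L\le G$ is a continuous homomorphism $\sigma:L\to\mathcal P$ such that $\deg\sigma(g)=g$, and $\sigma(g)\sim u_g$ uniformly on compact sets.

**Lemma 5.2.** *Let $e$ be an edge, and let $t\in\mathcal P$ be weakly mixing with degree in $A_e\setminus\{1\}$. Suppose that $t^m$ is $G_e$-central uniformly in $m$. Then $L_e$ has an exact lift with values in $C(t)$.*

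*Proof.* We have $t^mu_gt^{-m}\sim u_g$, uniformly in $m$ and on compact sets of $g\in L_e$. For $g\in G_e$ this follows from the hypothesis. For $g\in A_e$ it follows from Corollary 3.4. Property (1) combines the two cases.

Let $\mathcal K$ be the Hilbert space of square-integrable elements of degree $g$ and size $d'$. Let $\Pi$ be the rank one projection of $\mathcal K$ onto the line through $u_g$, resized to $d'$. All conjugates of $\Pi$ by powers of $\operatorname{Ad}t$ are within $o(1)$ of $\Pi$ in the Hilbert–Schmidt norm on $\mathcal K$.

Their closed convex hull therefore contains an invariant self-adjoint operator within $o(1)$ of $\Pi$. Its top eigenvalue is simple. A corresponding unit eigenvector $x$ is an eigenvector of $\operatorname{Ad}t$, and $x\sim u_g$.

By (E), $x$ is a bounded function. The element $x^*x$ is fixed by $\operatorname{Ad}t$, so it is scalar. Thus $x$ is a multiple of a unitary, whose class lies in $C(t)$ and is $\sim u_g$.

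It follows that the image of the closed subgroup $C(t)\cap\deg^{-1}(L_e)$ contains a neighbourhood of $1$ in $L_e$. Since $L_e$ is connected, the image is all of $L_e$. The degree map is injective on this subgroup by Lemma 5.1. Its inverse is continuous by the open mapping theorem for Polish groups. The estimates above are uniform on compact sets, so this inverse is an exact lift. ∎

**Lemma 5.3.** *There are exact lifts $\sigma_e$ of $L_e$, for all edges $e$, with a common restriction $\sigma_A$ to $A$. Each $\sigma_A(b)$ with $b\ne1$ is weakly mixing.*

*Proof.* Lemma 5.2 applied to $T$ gives $\sigma_{e_0}$. Let $\sigma_A$ be its restriction to $A$. The weak mixing statement follows from Lemma 5.1.

Suppose that $\sigma_e$ has been constructed, and that an edge $e'$ meets $e$ in a vertex $\beta$. Then $\beta$ is good. Choose $b\in A_{e'}\setminus\{1\}$ and put $t=\sigma_A(b)$.

The element $t$ commutes with $\sigma_e(G_\beta)$ in $\mathcal P$. The commutators of their representatives in $\mathcal U$ define a character of $G_\beta$, which is trivial because $G_\beta$ is perfect. So the representatives commute exactly. Since $\sigma_e(h)\sim u_h$, the powers $t^m$ are $G_\beta$-central uniformly in $m$.

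Let $\psi'(m)$ be given by Lemma 4.1 for $e'$ and $b$. Corollary 3.4 gives $t^m\sim\psi'(m)$ uniformly. Hence the $t^m$ are $G_{e'}$-central uniformly in $m$.

Lemma 5.2 now gives $\sigma_{e'}:L_{e'}\to C(t)$. Since $\sigma_A(A)\subset C(t)$, Lemma 5.1 shows that $\sigma_{e'}$ extends $\sigma_A$. Continue through the tree. ∎

For each $\alpha\in\Delta$, choose an edge $e\ni\alpha$, and let $\sigma_\alpha$ be the restriction of $\sigma_e$ to $G_\alpha A$. Let $\widehat G\le\mathcal P$ be generated by the images of the $\sigma_\alpha$. The next proof follows the classical arguments of Steinberg and Curtis–Tits.

**Proposition 5.4.** *The degree map $\widehat G\to G$ is an isomorphism.*

*Proof.* It is surjective because the $G_\alpha$ generate $G$.

Let $\widehat N$ be the normalizer of $\sigma_A(A)$ in $\widehat G$. It contains $\sigma_\alpha(G_\alpha\cap N_G(A))$ for each simple root $\alpha$, so it maps onto the Weyl group. For $\alpha\in\Phi$ put
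$$\widehat U_\alpha=\{x\in\widehat G:\ \deg x\in U_\alpha,\ x\text{ commutes with }\sigma_A(\exp\ker\alpha)\}.$$
By Lemma 5.1, the degree is injective on $\widehat U_\alpha$. For simple $\alpha$ it follows that $\widehat U_{\pm\alpha}=\sigma_\alpha(U_{\pm\alpha})$. The group $\widehat N$ permutes the $\widehat U_\alpha$ as the Weyl group permutes the roots. Hence $\widehat U_\alpha\to U_\alpha$ is bijective for every $\alpha\in\Phi$.

*The unipotent subgroup lifts.* Given non-proportional roots $\alpha,\beta$, choose $b\ne1$ in $\exp(\ker\alpha\cap\ker\beta)$. This is possible because the rank is at least three. For every $\mu$ in the span of $\alpha$ and $\beta$, the group $\widehat U_\mu$ lies in $C(\sigma_A(b))$, where the degree is injective. So the commutator relations of $G$ lift:
$$[\widehat U_\alpha,\widehat U_\beta]\subset\langle\widehat U_\mu:\mu\in\Phi\cap(\mathbb R_{>0}\alpha+\mathbb R_{>0}\beta)\rangle .\tag{5}$$

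Order the positive roots by a reduced expression for the longest Weyl element. The roots $\mu$ in (5) then lie between $\alpha$ and $\beta$. Hence each $\widehat U_\alpha$ normalizes the group generated by the later ones. So every element of $\widehat U=\langle\widehat U_\alpha:\alpha>0\rangle$ is an ordered product of elements of the $\widehat U_\alpha$. Such products are unique in $U=\langle U_\alpha:\alpha>0\rangle$, so the degree is injective on $\widehat U$.

*Bruhat decomposition.* We claim that $X=\widehat U\widehat N\widehat U$ equals $\widehat G$. It is stable under left multiplication by $\widehat U$ and by $\sigma_A(A)$. It remains to check stability under any $r\in\sigma_\alpha(G_\alpha\cap N_G(A))$ representing the reflection in a simple root $\alpha$.

By (5), $\widehat U=\widehat U'\widehat U_\alpha$, where $\widehat U'$ is generated by the other positive root groups. The element $r$ normalizes $\widehat U'$. So it suffices to show that $r\widehat U_\alpha w\subset X$ for $w\in\widehat N$.

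If $w^{-1}\alpha>0$, this follows from $\widehat U_\alpha w\subset w\widehat U$. Otherwise $(rw)^{-1}\alpha>0$. The Bruhat decomposition of $G_\alpha$, lifted by $\sigma_\alpha$, then gives
$$r\widehat U_\alpha w=\widehat U_{-\alpha}rw\subset\widehat U_\alpha\widehat N\widehat U_\alpha rw\subset X .$$

*The kernel is trivial.* Suppose that $vwv'\in\widehat U\widehat N\widehat U$ has degree $1$. Then $\deg w\in U\cap N_G(A)=\{1\}$. As $w$ normalizes $\sigma_A(A)$ and has degree $1$, it centralizes $\sigma_A(A)$. Lemma 5.1 gives $w=1$. Then $vv'=1$ by injectivity on $\widehat U$. ∎

*Proof of Theorem 2.1.* Let $\sigma:G\to\widehat G$ be the inverse of the degree map. By (B) and (1), $\sigma(g)\sim u_g$ uniformly on compact sets. By (B), $\sigma$ also maps each compact set into a compact subset of $\widehat G$. The degree is continuous and injective on that subset, so $\sigma$ is continuous.

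By Bargmann's theorem [Ba], a continuous projective unitary representation of a simply connected semisimple Lie group lifts to a unitary representation. So $\sigma$ lifts to a continuous homomorphism $\tilde\sigma:G\to\mathcal U$. Phases cancel in commutators, and $G$ is generated by commutators. Hence (B) gives
$$\tilde\sigma(g)\approx u_g\quad\text{uniformly on compact sets.}$$

The representation $\tilde\sigma$ on $L^2(Z;\mathbb C^{d'})$, together with the action of $L^\infty(Z)$, is a transitive system of imprimitivity. By Mackey's theorem [Ma], it is induced from $\Gamma$. That is, there are a representation $\pi:\Gamma\to U(d')$ and a measurable map $B:Z\to U(d')$ with
$$\tilde\sigma(g)(z)=B(gz)\pi(c(g,z))B(z)^*$$
for each $g$ and almost every $z$.

Lemma 2.2 now gives a constant unitary $B_0$ with $\varphi(\gamma)\approx B_0\pi(\gamma)B_0^*$ for every $\gamma\in\Gamma$. ∎

## 6. Proofs of the main results

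### Theorem A(2)

We use the following result of Alekseev, Liu and Thom [ALT, Theorem B, applied to a Kazhdan group].

> If $\Lambda$ is a discrete Kazhdan group and $\varphi:\Lambda\to U(\prod_\omega M_{d_n})$ is a homomorphism into a tracial matrix ultraproduct, then the relative commutant of $\varphi(\Lambda)$ equals $\prod_\omega\mathcal A_n$ for some unital $*$-subalgebras $\mathcal A_n\subset M_{d_n}$.

Apply it to an asymptotic representation $\varphi$ of $\widetilde\Gamma$. Each $\varphi(\gamma)$ asymptotically commutes with all unitaries of $\mathcal A_n$, uniformly. After averaging over these unitaries and taking polar factors, we may assume that $\varphi$ takes values in the commutant of $\mathcal A_n$.

Write $1=\sum_ip_i$ with each $p_i$ a minimal projection of $\mathcal A_n$. Then $\varphi=\bigoplus_i\varphi_i$. For block diagonal $x=\bigoplus x_i$, the conditional expectation onto $\mathcal A_n$ is $E(x)=\bigoplus\operatorname{tr}(x_i)p_i$, where $\operatorname{tr}$ is the normalized trace of the block.

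Property (T), applied to conjugation on the ultraproduct, gives a finite generating set $S$ and a constant $C$ with
$$\|x-E(x)\|^2\le C\sum_{s\in S}\|[\varphi(s),x]\|^2+o(1)\tag{6}$$
for every bounded sequence $x$. Enumerate $\widetilde\Gamma^2$ as $(\gamma_j,\gamma_j')_{j\geq 1}$. Using the normalized norm of the $i$-th block, define
$$\eta_i=\max_{\|x_i\|_\infty\le1}\Big(\|x_i-\operatorname{tr}x_i\|^2-C\sum_{s\in S}\|[\varphi_i(s),x_i]\|^2\Big),$$
$$\zeta_i=\sum_j2^{-j}\|\varphi_i(\gamma_j\gamma_j')-\varphi_i(\gamma_j)\varphi_i(\gamma_j')\|^2 .$$
Both are nonnegative, and their averages weighted by block dimension tend to zero. For $\eta_i$, this follows by applying (6) to the direct sum of the maximizers.

After discarding blocks of total dimension $o(d)$, we therefore have $\max_i(\eta_i+\zeta_i)\to0$. Every sequence of remaining blocks is then an irreducible asymptotic representation. By Theorem 2.1, the remaining blocks are uniformly asymptotic to representations of dimensions $(1+o(1))\operatorname{rank}p_i$. By adding trivial summands, we may assume these dimensions are at least $\operatorname{rank}p_i$.

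Take the direct sum of these representations, with the trivial representation on the discarded blocks. It is asymptotic to $\varphi$. ∎

### Theorem A(1)

**Lemma 6.1.** *A flexibly HS-stable Kazhdan group $\Lambda$ is flexibly P-stable.*

*Proof.* Let $\varphi$ be an asymptotic representation by permutation matrices. After adding fixed points and trivial summands, we may assume that $\varphi(\gamma)\approx\pi(\gamma)$ for a representation $\pi$ of the same dimension $d$.

Let $K$ be the closure of $\pi(\Lambda)$ in $U(d)$, and let $v_1,\dots,v_d$ be the standard basis. The unit vector $w=d^{-1/2}\sum_iv_i\otimes v_i\otimes v_i$ satisfies
$$|(M\otimes M\otimes\overline M)w-w|\le3\|M-P\|$$
for every unitary $M$ and every permutation matrix $P$. By property (T), $w$ is within $o(1)$ of a $K$-invariant vector. Hence, uniformly for $M\in K$,
$$\frac1d\sum_i\min_j|Mv_i-v_j|^2\le\frac2d\sum_{i,j}|M_{ji}|^2(1-\operatorname{Re}M_{ji})=|(M\otimes M\otimes\overline M)w-w|^2\to0 .\tag{7}$$

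Define a $K$-invariant measure of total mass $d$ on the unit sphere by
$$\mathfrak m(E)=\int_K\#\{i:Mv_i\in E\}\,dM .$$
Since the $Mv_i$ are orthonormal, every set of diameter less than $\sqrt2$ has mass at most $1$.

Let $B(x)$ be the open ball of radius $1/10$ about $x$, and put $X=\{x:\mathfrak m(B(x))>1/2\}$. Suppose $x,y\in X$ and $|x-y|<1$. Then $B(x)\cup B(y)$ has mass at most $1$, so the balls meet and $|x-y|<1/5$. Thus $|x-y|<1$ is a $K$-invariant equivalence relation on $X$. Let $Y$ be the set of classes, on which $\Lambda$ acts.

By (7), $\sum_j\mathfrak m(B(v_j))=d-o(d)$, and each term is at most $1$. Hence $I=\{j:v_j\in X\}$ has $d-o(d)$ elements, and the balls $B(v_j)$ with $j\in I$ carry mass $d-o(d)$.

The set $I$ injects into $Y$. Balls about inequivalent points of $X$ are disjoint and have mass greater than $1/2$, so $|Y\setminus I|=o(d)$.

For fixed $\gamma$, all but $o(d)$ indices $j$ satisfy $j\in I$, $\varphi(\gamma)j\in I$ and $|\pi(\gamma)v_j-v_{\varphi(\gamma)j}|<1$. At these indices, the action of $\gamma$ on $Y$ agrees with $\varphi(\gamma)$. ∎

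Now pull an asymptotic permutation representation of $\Gamma$ back to $\widetilde\Gamma$. By Theorem A(2) and Lemma 6.1, it is asymptotic to genuine actions of $\widetilde\Gamma$.

The central subgroup $\pi_1(G)$ is finitely generated, and each generator moves $o(d)$ points. Its fixed set is therefore invariant and omits only $o(d)$ points. Making the action trivial outside this set gives the required action of $\Gamma$. ∎

### Theorem A(3)

Suppose that $\pi_1(G)$ has finite image in the profinite completion of $\widetilde\Gamma$. Finitely generated linear groups are residually finite, by Mal'cev's theorem. So $\pi_1(G)$ acts through one fixed finite quotient in all finite-dimensional representations of $\widetilde\Gamma$.

By part (2), an asymptotic representation of $\Gamma$ is asymptotic to representations $\pi$ of $\widetilde\Gamma$, and $\pi(z)\approx1$ for each $z\in\pi_1(G)$. Averaging over the finite quotient shows that the projection onto the $\pi_1(G)$-fixed vectors is $\approx1$. This projection commutes with $\pi$. Replacing $\pi$ by the trivial representation on the complement gives the required representation of $\Gamma$.

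The converse is the known obstruction from projective representations [ISW, Do]. Suppose the image is infinite. Consider the characters $\chi$ of $\pi_1(G)$ for which some finite-dimensional unitary representation of $\widetilde\Gamma$ restricts to $\chi\cdot\mathrm{Id}$. They form an infinite subgroup of a compact metrizable group.

So there are such representations $\pi_n$ with characters $\chi_n\to1$ and $\chi_n\ne1$. Composing with a section $\Gamma\to\widetilde\Gamma$ gives an asymptotic representation of $\Gamma$.

Suppose it were asymptotic to representations $\rho_n$ of $\Gamma$. Then the rectangular identity matrix would be almost invariant under the action $x\mapsto\pi_n(\gamma)x\rho_n(\gamma)^*$ of $\widetilde\Gamma$. Property (T) would give a nonzero intertwiner, which is impossible since $\chi_n\ne1$. ∎

### The corollaries

Corollary B follows from Theorem A, the finiteness of the fundamental groups of $\mathrm{SL}_n(\mathbb R)$ and $\mathrm{PSL}_n(\mathbb R)$, and Deligne's theorem.

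For Corollary C, the theorems of Deligne and Mal'cev show that every finite-dimensional representation of $D_g$ kills $2\mathbb Z$. By Theorem A(2), in the ultrafilter form proved above, so does every homomorphism from $D_g$ to the unitary group of a tracial matrix ultraproduct. The image of $2\mathbb Z$ is nontrivial in $D_g$, and in $D_g/k\mathbb Z$ for $k\ge3$. Hence none of these groups is hyperlinear. Sofic groups are hyperlinear, so none of them is sofic. ∎
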